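# Lattice point estimates for rotated convex bodies without smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo showed that almost every rotation of a smooth convex body of finite type in $\mathbb R^d$, $d\ge3$, has a lattice point remainder that is smaller than Hlawka's bound by a power. We obtain a power saving for every convex body, with no assumption on regularity or curvature, and uniformly over all translations. In three dimensions the remainder is $O(R^{3/2-\sigma})$. This follows from a maximal inequality that depends on the body only through its volume. The proof rests on an estimate for exponential sums over random lattices, given in an appendix, which uses only two derivatives of the phase.

## 1. Introduction and main results

A convex body is a compact convex set $K\subset\mathbb R^d$ with nonempty interior. Its lattice point remainder is
$$P(K):=\#(K\cap\mathbb Z^d)-|K|.$$
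If $\partial K$ is sufficiently smooth and has positive Gaussian curvature, then Hlawka's theorem [Hl] states that
$$P(RK)=O(R^{a_d}),\qquad a_d:=d-2+\frac2{d+1}=\frac{d(d-1)}{d+1}.\tag{1.1}$$
Without curvature this fails: a cube parallel to the axes has a remainder of order $R^{d-1}$. Such examples depend on the rationality of their normals. One therefore asks for the size of $P(R\theta K)$ for almost every $\theta\in SO(d)$.

Bounds with the exponent $a_d$ for rotated bodies are due to Randol [Ra] for analytic boundaries and to Colin de Verdière [CV] for smooth boundaries with $d\le7$. Iosevich–Sawyer–Seeger [ISS] treated convex bodies of finite type, with a logarithmic loss. Guo [Gu] asked whether the exponent can be lowered. He proved that, for $d\ge3$ and an explicit $\zeta_d>0$,
$$P(R\theta K)=O_\theta(R^{a_d-\zeta_d})\quad\text{for a.e. }\theta,\tag{1.2}$$
provided $\partial K$ is smooth and of finite type. For polytopes, Skriganov [Sk] obtained polylogarithmic bounds.

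Less is known for arbitrary convex bodies. In the plane, Brandolini–Colzani–Iosevich–Podkorytov–Travaglini [BCIPT] proved (1.1) for almost every rotation, up to a logarithm. In higher dimensions, the average Fourier decay established by Varchenko [Va] for smooth bodies and by Brandolini–Hofmann–Iosevich [BHI] for all convex bodies gives the exponent $a_d$ in the mean over $\theta$, for each fixed $R$. It does not give this exponent for one rotation and all $R$. To our knowledge, even that statement was open for general convex bodies in every dimension $d\ge3$. The survey [Sc, §3] describes the state of the subject. It asks, in the planar setting, what structure of the boundary is needed to get below the classical exponent.

We show that for $d\ge3$ convexity suffices. Set
$$D(K):=\sup_{0<s\le1}\ \sup_{x\in\mathbb R^d}|P(sK+x)|,$$
and let $d\theta$ be the Haar probability measure on $SO(d)$.

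**Theorem 1.1.** *Let $d\ge3$. There are constants $C>0$ and $\sigma\in(0,\frac2{d+1})$, depending only on $d$, such that every convex body $K\subset\mathbb R^d$ satisfies*
$$\int_{SO(d)}D(\theta K)\,d\theta\le C\,(1+|K|)^{\frac{d-1}{d+1}-\sigma}.\tag{1.3}$$

For individual rotations this has the following consequence, with the same $\sigma$.

**Theorem 1.2.** *Let $d\ge3$ and let $K\subset\mathbb R^d$ be a convex body. There is a set $\mathcal E\subset SO(d)$ with the following properties.*

(i) *For $\theta\notin\mathcal E$ and all $R\ge1$,*
$$\sup_{x\in\mathbb R^d}|P(R\theta K+x)|\le C_{K,\theta}\,R^{a_d-\sigma}.$$

(ii) *The Hausdorff dimension of $\mathcal E$ is at most $\dim SO(d)-\sigma$. In particular, $\mathcal E$ is a null set.*

**Remark 1.3.** We do not compute $\sigma$, and we do not claim that it exceeds the value $\zeta_d$ in (1.2) on Guo's class. What is new is the removal of all hypotheses on $\partial K$, together with the uniformity in $x$ and, in (1.3), in the shape of $K$. The best exponent is not determined here. Since balls are invariant under rotations, any exponent admissible in Theorem 1.2 is also admissible in the sphere problem.

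**Remark 1.4.** We cut $K$ into cells, each of which contributes $O(1)$ to (1.3). This alone gives (1.3) with $\sigma=0$. The gain comes from cancellation between cells of volume close to one.

Several ingredients are borrowed.

- The cells are versions of Macbeath regions. These were applied to lattice points by Bárány–Larman [BL], and to randomly placed lattices by Bárány–Matoušek [BM].
- The count in Lemma 2.2 is a variant of Dudley's argument [Du].
- The passage from random rotations to random lattices is Margulis' thickening argument.
- Convex envelopes are used for $C^{1,1}$ extension as in [ALM].
- The appendix uses the large values method of Halász and Montgomery [Mo].

Section 2 contains the estimates for a single boundary layer, and Section 3 deduces the theorems. The exponential sum estimate is proved in Appendix A, which depends only on Section 2.1.

Throughout, $n=d-1$, $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. We write $x=(x',x_d)\in\mathbb R^n\times\mathbb R$. The ball of radius $r$ about $0$ is $\mathbb B_r$, and matrices carry the Hilbert–Schmidt norm. We fix a smooth $\varrho:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The positive constants $C,c$ may change from line to line. They and all implicit constants depend only on $d$, except in the proof of Theorem 1.2.

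## 2. Boundary layer estimates

### 2.1. Random lattices

Let $X$ be the space of lattices of covolume one in $\mathbb R^d$, with its $SL_d(\mathbb R)$-invariant probability measure $\mu$. Put $N(\Lambda):=\sum_{z\in\Lambda}e^{-\pi|z|^2}$, and let $\Lambda^*$ be the dual lattice. Poisson summation gives
$$\sup_x\sum_{z\in\Lambda}e^{-\pi|z-x|^2}=N(\Lambda)=N(\Lambda^*).\tag{2.1}$$
Covering by unit balls, we obtain
$$\#\big(\Lambda\cap(x+\mathbb B_U)\big)\lesssim U^dN(\Lambda),\qquad U\ge1.\tag{2.2}$$
Any ball of radius $1/2$ contains at most $\#(\Lambda\cap\mathbb B_1)$ points of $\Lambda$, so $N(\Lambda)\asymp\#(\Lambda\cap\mathbb B_1)$. For $b\in SL_d(\mathbb R)$ with $\|b-I\|\le1/2$, (2.2) implies
$$N(b\Lambda)\asymp N(\Lambda),\qquad|N(b\Lambda)-N(\Lambda)|\lesssim\|b-I\|\,N(\Lambda).\tag{2.3}$$

We use three known results.

- (Siegel [Si]) $\int_X\#(\Lambda\cap E\setminus\{0\})\,d\mu=|E|$ for Borel sets $E$.
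- (Rogers [Ro]) For $d\ge3$ the function $\#(\Lambda\cap\mathbb B_1)$ belongs to $L^2(\mu)$. Hence so does $N$.
- (Exponential mixing, see [KM, §3]) There is an $L^2$-Sobolev norm $\|\cdot\|_*$ on $X$ such that, for smooth $f,\Psi$ of finite norm and $g\in SL_d(\mathbb R)$,
$$\Big|\int f(g\Lambda)\Psi(\Lambda)\,d\mu-\int f\,d\mu\int\Psi\,d\mu\Big|\lesssim\|g\|^{-c}\|f\|_*\|\Psi\|_*.$$

For $g\in SL_d(\mathbb R)$ define
$$\mathbb E_gf:=\int_{SO(d)}f(g\theta\mathbb Z^d)\,d\theta.$$

**Lemma 2.1.** *The following hold uniformly in $g$.*

(i) *$\mathbb E_gN^2\lesssim1$, and $\mathbb E_g\#(\Lambda\cap E\setminus\{0\})\lesssim|E|$ for every ellipsoid $E$ centered at $0$.*

(ii) *Suppose that $|f|\le M$, and that $|f(b\Lambda)-f(\Lambda)|\le M\|b-I\|$ whenever $\|b-I\|\le1/2$. Then $|\mathbb E_gf-\int f\,d\mu|\lesssim M\|g\|^{-c}$.*

*Proof.* By changing $g$ we may take $E=\mathbb B_r$. By the singular value decomposition we may then assume that $g$ is diagonal with positive nondecreasing entries. In this case $\|gbg^{-1}-I\|\le\|b-I\|$ for upper triangular $b$.

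Let $0<\varepsilon\le1/2$. On the group of upper triangular matrices with positive diagonal and determinant one, take a probability measure $m_\varepsilon$ given by a smooth bump function at scale $\varepsilon$, supported in $\|b-I\|\le\varepsilon$. By the Iwasawa decomposition, $(b,\theta)\mapsto b\theta$ is a diffeomorphism onto $SL_d(\mathbb R)$. Hence the law of $b\theta\mathbb Z^d$ is $\Psi_\varepsilon\,d\mu$, where $\Psi_\varepsilon$ is smooth, is supported in a fixed compact set, and satisfies $\|\Psi_\varepsilon\|_*\lesssim\varepsilon^{-C}$. Thus
$$\iint f\big((gbg^{-1})\,g\theta\mathbb Z^d\big)\,d\theta\,dm_\varepsilon(b)=\int f(g\Lambda)\Psi_\varepsilon(\Lambda)\,d\mu.\tag{2.4}$$

For $\varepsilon=1/2$ and $f\ge0$, the right side is $O(\int f\,d\mu)$. Taking $f=N^2$ and $f=\#(\Lambda\cap\mathbb B_{2r}\setminus\{0\})$ gives (i).

In (ii), the left side of (2.4) is $\mathbb E_gf+O(M\varepsilon)$. Mollifying $f$ on the group at scale $\varepsilon$ changes it by $O(M\varepsilon)$ and makes its Sobolev norm $O(M\varepsilon^{-C})$. By mixing, the total error is $O(M\varepsilon+M\varepsilon^{-C}\|g\|^{-c})$. Take $\varepsilon$ comparable to a small negative power of $\|g\|$. ∎

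For a function $f$ on $\mathbb R^d$ and $R>0$, set
$$\mathcal M_R[f](\Lambda):=R^d\sup_{1\le s\le2}\ \sup_{x\in\mathbb R^d}\Big|\sum_{z\in\Lambda\setminus\{0\}}f(sRz)\,e(x\cdot z)\Big|.$$
Suppose that $|f|\le f_0$, where $f_0$ is a nonincreasing function of a positive definite quadratic form. Applying Lemma 2.1(i) to the level sets of $f_0$ gives
$$\mathbb E_g\mathcal M_R[f]\lesssim\int f_0.\tag{2.5}$$

### 2.2. A partition of unity

For the rest of Section 2, $K_0$ is a convex body with $\mathbb B_1\subset K_0\subset\mathbb B_d$. The function $\delta(x):=\operatorname{dist}(x,\partial K_0)$ is concave on $K_0$.

We use the universal barrier of Nesterov–Nemirovskii ([NN, Theorem 2.5.1]; see also [Ne, Theorems 4.1.5, 4.1.6 and 4.2.5]). It is a smooth function $\Phi$ on $\operatorname{int}K_0$ with positive definite Hessian. With $|v|_x:=(v\cdot\Phi''(x)v)^{1/2}$, it has the following properties.

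- (B1) If $r=|y-x|_x<1$, then $y\in\operatorname{int}K_0$ and $(1-r)|v|_x\le|v|_y\le(1-r)^{-1}|v|_x$ for all $v$.
- (B2) $|\nabla\Phi(x)\cdot v|\lesssim|v|_x$ for all $v$.
- (B3) If $x+v\in K_0$ and $\nabla\Phi(x)\cdot v\ge0$, then $|v|_x\lesssim1$.

Let $E_x:=\{v:|v|_x\le1\}$. By (B1), its shortest semiaxis is at most $\delta(x)$. It is also $\gtrsim\delta(x)$, because (B3) applies to $v$ or to $-v$ whenever $|v|=\delta(x)$. By (B2) it follows that $|\nabla\Phi(x)|\lesssim1/\delta(x)$.

Choose a maximal family of points $x_i$ for which the sets $x_i+\frac1{10}E_i$ are disjoint, where $E_i:=E_{x_i}$. By (B1), the sets $x_i+\frac14E_i$ cover $\operatorname{int}K_0$. If two of the sets $x_i+\frac12E_i$ meet, the corresponding norms are comparable. By volume, each of these sets therefore meets only $O(1)$ others. Normalizing bump functions, we obtain a nonnegative partition of unity on $\operatorname{int}K_0$,
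$$1=\sum_i\psi_i,\qquad\psi_i(x)=\chi_i\big(A_i^{-1}(x-x_i)\big),\qquad A_i:=\Phi''(x_i)^{-1/2}.$$
Here the $\chi_i$ are supported in $\mathbb B_{1/2}$, and their derivatives of each order are uniformly bounded. By concavity, $\frac12\delta(x_i)\le\delta\le\frac32\delta(x_i)$ on $x_i+\frac12E_i$.

For $h\in2^{\mathbb Z}$ put
$$I_h:=\{i:h\le\delta(x_i)<2h\},\qquad F_h:=\sum_{i\in I_h}\psi_i.$$
Let $w_{i1}\ge\dots\ge w_{id}$ be the semiaxes of $E_i$, so that $w_{id}\asymp h$ for $i\in I_h$. Given $B\ge2$, we call $i\in I_h$ *round* if
$$B^{-1}\sqrt h\le w_{ij}\le B\sqrt h\qquad(1\le j\le n).$$
Let $u_i$ be the unit vector pointing from $x_i$ to a nearest boundary point. Then
$$\max_{y\in K_0}\,(y-x_i)\cdot u_i=\delta(x_i)<2h.\tag{2.6}$$

**Lemma 2.2.** (i) *$\#I_h\lesssim h^{-n/2}$, and all but $O(B^{-1}h^{-n/2})$ of these indices are round.*

(ii) *If $i$ is round and $|A_i\xi|\le1$, then $|\xi|\lesssim h^{-1}$ and $\operatorname{dist}(\xi,\mathbb Ru_i)\lesssim Bh^{-1/2}$.*

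(iii) *A ball of radius $\sqrt h$ contains $x_i$ for $O(B^C)$ round indices $i$. The same holds for $u_i$.*

*Proof.* (i) The map $x\mapsto x+h\nabla\Phi(x)$ is injective and sends $\{\delta\ge h/2\}$ into a fixed ball. On $x_i+\frac1{10}E_i$ its Jacobian is $\gtrsim\prod_{j\le d}(1+hw_{ij}^{-2})$. Hence $\sum_{i\in I_h}\prod_{j\le d}(w_{ij}+h/w_{ij})\lesssim1$. The factor with $j=d$ is at least $1/2$, so
$$\sum_{i\in I_h}\prod_{j=1}^n\Big(\frac{w_{ij}}{\sqrt h}+\frac{\sqrt h}{w_{ij}}\Big)\lesssim h^{-n/2}.$$
This gives both claims.

(ii) The first bound follows from $w_{id}\asymp h$. Let $\pi$ be the orthogonal projection onto the span of the $n$ longest axes of $E_i$. Then $|\pi\xi|\le Bh^{-1/2}$. Since $x_i+E_i\subset K_0$, (2.6) gives $|A_iu_i|\le2h$, whence $|\pi u_i|\le2B\sqrt h$. The second bound follows.

(iii) For round $i$, the disjoint sets $x_i+\frac1{10}E_i$ have volume $\gtrsim B^{-n}h^{1+n/2}$. Those with center in the given ball lie in the intersection of $\{\delta\le3h\}$ with a ball of radius $O(B\sqrt h)$. As $\partial K_0$ is uniformly Lipschitz, this intersection has volume $O(B^nh^{1+n/2})$. This proves the claim for $x_i$.

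The injective map $h\nabla\Phi$ sends the same sets to disjoint sets of volume $\asymp h^d/|E_i|\gtrsim B^{-n}h^{n/2}$. By (B1) and (B2), the $i$th image lies in $\{|A_i\xi|\le Ch\}$. By (ii), the images with $u_i$ in the given ball lie in one tube of length $O(1)$ and radius $O(B\sqrt h)$. Comparing volumes finishes the proof. ∎

### 2.3. Comparison with a uniformly convex function

We split the round indices into $2d$ classes, according to the position and sign of a largest coordinate of $u_i$. After a rotation it suffices to treat a class $I$ in which $u_{i,d}\ge|u_{i,j}|$ for all $j$. For $i\in I$ put
$$\eta_i:=u_i'/u_{i,d}\in[-1,1]^n,\qquad\ell_i(\eta):=x_i\cdot(\eta,1).$$

**Lemma 2.3.** *After removing $O(B^{-1}h^{-n/2})$ indices from $I$, there is $G\in C^\infty(\mathbb R^n)$ with $B^{-C}\le G''\le B^C$ such that, for all remaining $i$ and all $\eta$,*
$$|G(\eta)-\ell_i(\eta)|\le B^C\big(h+|\eta-\eta_i|^2\big),\qquad|\nabla G(\eta)-x_i'|\le B^C\big(\sqrt h+|\eta-\eta_i|\big).\tag{2.7}$$

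*Proof.* We begin with an observation about a convex function $\varphi$ on $\mathbb R^n$ with Lipschitz constant $O(1)$. The positive measure $\Delta\varphi$ has mass $O(r^{n-1})$ on balls of radius $r$. Fix a bounded region and a large number $M$. By the weak type maximal inequality, every point $\eta^*$ of the region outside a set of measure $O(1/M)$ satisfies
$$\Delta\varphi\big(\{|\eta-\eta^*|<r\}\big)\le cMr^n\qquad\text{for all }r>0.$$
Let $\ell$ be a supporting affine function at such a point. By Green's formula, the means of $\varphi-\ell\ge0$ over spheres of radius $r$ about $\eta^*$ are $O(cMr^2)$. For small $c$, subharmonicity then gives
$$\ell\le\varphi\le\ell+M|\cdot-\eta^*|^2.$$

Now suppose that an affine function $\ell_0\le\varphi$ satisfies $(\varphi-\ell_0)(\eta_0)\lesssim h$, where $|\eta_0-\eta^*|\le\sqrt h$. The quadratic $\ell+M|\cdot-\eta^*|^2-\ell_0$ is nonnegative, and it is $O(Mh)$ at $\eta_0$. Hence
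$$\varphi\le\ell_0+M'\big(h+|\cdot-\eta_0|^2\big),\qquad M':=CM.\tag{2.8}$$

We apply this to the two functions
$$\varphi(\eta):=\max_{x\in K_0}x\cdot(\eta,1),\qquad\varphi^*(y):=\max_{\eta\in[-2,2]^n}\big(y\cdot\eta-\varphi(\eta)\big).$$
We have $\ell_i\le\varphi$, and $(\varphi-\ell_i)(\eta_i)\lesssim h$ by (2.6). Likewise, $\ell_i^*(y):=y\cdot\eta_i-\varphi(\eta_i)$ lies below $\varphi^*$, and
$$\ell_i^*(x_i')\le\varphi^*(x_i')\le-x_{i,d}\le\ell_i^*(x_i')+Ch.$$
In particular $x_{i,d}=-\varphi^*(x_i')+O(h)$. So Lemma 2.2(iii) shows that the balls of radius $\sqrt h$ about the points $x_i'$ have overlap $O(B^C)$. The same is true for the points $\eta_i$.

Take $M$ to be a large power of $B$. Then only $O(B^{-1}h^{-n/2})$ of these balls are contained in the respective exceptional sets, and we remove the corresponding indices. For the others, (2.8) holds both for $(\varphi,\ell_i,\eta_i)$ and for $(\varphi^*,\ell_i^*,x_i')$.

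For $\eta\in[-2,2]^n$, use $\varphi(\eta)\ge y\cdot\eta-\varphi^*(y)$ with $y=x_i'+(\eta-\eta_i)/(2M')$. For all remaining $i,j$ we get, on this cube,
$$q_i^-:=\ell_i+\frac{|\cdot-\eta_i|^2}{4M'}-M'h\ \le\ \varphi\ \le\ q_j^+:=\ell_j+M'\big(h+|\cdot-\eta_j|^2\big).$$
Outside the cube we have $|\eta-\eta_j|\gtrsim1+|\eta|$. Since $M'$ is large, $q_i^-\le q_j^+$ holds there too.

Let $q(\eta):=|\eta|^2/(4M')$, and let $G$ be the sum of $q$ and the convex envelope of $\min_jq_j^+-q$. Each $q_i^--q$ is affine, so $q_i^-\le G\le q_i^+$. An upper bound for the second differences $f(\eta+y)+f(\eta-y)-2f(\eta)$ that is uniform in $\eta$ passes from $f$ to its convex envelope. To see this, translate all points of a convex combination by $\pm y$. Consequently $(2M')^{-1}\le G''\le2M'$ in the sense of distributions.

Mollifying at scale $\sqrt h$ makes $G$ smooth and gives the first bound in (2.7). The second follows from the first by Taylor's formula, with increments of length $\sqrt h+|\eta-\eta_i|$. ∎

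### 2.4. Estimates for one layer

**Proposition 2.4.** *There is $\beta\in(0,1)$ such that the following hold uniformly in $K_0$, $g$, $R$ and $h$.*

(i) *$\mathbb E_g\mathcal M_R[\hat F_h]\lesssim h^{-n/2}$.*

(ii) *If $R^dh^{(d+1)/2}\le h^{-\beta}$, then $\mathbb E_g\mathcal M_R[\hat F_h]\lesssim h^{-n/2+\beta}$.*

*Proof.* We have
$$\hat\psi_i(\xi)=\det A_i\ \hat\chi_i(A_i\xi)\,e(-x_i\cdot\xi),\qquad|\hat\chi_i(y)|\lesssim(1+|y|)^{-d-1}.$$
By (2.5), each index contributes $O(1)$. Thus (i) follows from Lemma 2.2(i).

For (ii) we may assume that $h$ is small. Put $B:=h^{-\beta}$ and $\tau:=h^{-\beta'}$, where $0<\beta\ll\beta'\ll1$ are chosen at the end. The exponents $C$ below do not depend on $\beta$ or $\beta'$.

*Step 1: truncation.* At a cost of $O(B^{-1}h^{-n/2})$, we keep only the round indices retained by Lemma 2.3. We treat one class at a time. The rotation used in Section 2.3 merely changes $g$.

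Multiply $\hat\psi_i$ by $\varrho(|A_i\xi|/B)$. The error is $O(\det A_i\,(B+|A_i\xi|)^{-d-1})$, which costs $O(1/B)$ per index by (2.5). The truncated function is $O(B^nh^{(d+1)/2})$. By Lemma 2.2(ii), it is supported where
$$|\xi_d|\lesssim Bh^{-1},\qquad|\xi'-\xi_d\eta_i|\lesssim B^2h^{-1/2}.$$

Next make a smooth dyadic decomposition in $|\xi_d|$. The part with $|\xi_d|\le B^{-C_1}h^{-1}$ is supported in a centered ellipsoid of volume $O(B^{2n-C_1}h^{-(d+1)/2})$. For $C_1=3n+1$ it also costs $O(1/B)$ per index.

There remain $O(\log B)$ ranges $\lambda/2\le\pm\xi_d\le2\lambda$, with $B^{-C}\le\lambda h\le B^C$. Fix one of them. Reflection and complex conjugation do not change $\mathcal M_R$. We may therefore assume that $\xi_d>0$ and that the oscillating factors are $e(x_i\cdot\xi)$.

*Step 2: a common phase.* On the support of the $i$th term, $|\xi'/\xi_d-\eta_i|\le B^C\sqrt h$. By Lemma 2.2(iii), at most $B^C$ terms are nonzero at any point. By (2.7), the function
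$$x_i\cdot\xi-\xi_dG(\xi'/\xi_d)$$
is $O(B^C)$ on this support, and its $\xi'$-gradient is $O(B^C\sqrt h)$. It is homogeneous of degree one, so it is reproduced by $\xi\cdot\nabla$. Also $\|A_i\|\lesssim B\sqrt h$. Hence the sum over $i$ has the form
$$h^{(d+1)/2}\,a(\xi)\,e\big(\xi_dG(\xi'/\xi_d)\big),\qquad|a|+|\xi\cdot\nabla a|+h^{-1/2}|\nabla_{\xi'}a|\le B^C.\tag{2.9}$$

*Step 3: rescaling.* Let $\alpha:=(\tau/\lambda)^{1/2}$. Split (2.9) into $O(\alpha^{-n})$ sectors as in (A.1)–(A.2). In the sector $\nu$, substitute $\xi=\lambda T_\nu\zeta$. The phase becomes $\tau H_\nu(\zeta)$ plus a linear function, where $H_\nu$ is a $B^C$-phase in the sense of Definition A.1. The linear function is absorbed by the supremum over $x$.

We have $\nabla_{\zeta'}=\lambda\alpha\nabla_{\xi'}$ and $\lambda\alpha\sqrt h=(\tau\lambda h)^{1/2}$. The radial derivative is unchanged, and together with $\nabla_{\zeta'}$ it controls the full gradient. So the new amplitude, divided by $B^C$, satisfies (A.3).

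The point $\xi=Rz$ corresponds to $\zeta=g_\nu z/Z$, where
$$Z^d=\lambda^d\alpha^nR^{-d}=\tau^{n/2}\lambda^{(d+1)/2}R^{-d}\ge B^{-C}\tau^{n/2}\ge1.$$
Here we used the hypothesis of (ii). Let $\mathcal S_\nu$ be the corresponding maximal sum (A.4). Since $h^{(d+1)/2}R^dZ^d\le B^Ch^{-n/2}\alpha^n$, the contribution of (2.9) is at most
$$B^Ch^{-n/2}\,\alpha^n\sum_\nu\mathbb E_{g_\nu g}\mathcal S_\nu.\tag{2.10}$$

*Step 4: conclusion.* By Corollary A.5, a term in this sum is $O(B^C\tau^{-\kappa})$ if $\|g_\nu g\|\ge\tau^{C_0}$, and it is $O(1)$ in any case. Suppose that both $\nu$ and $\nu'$ violate the condition. Since $\|b^{-1}\|\lesssim\|b\|^n$ on $SL_d(\mathbb R)$,
$$|\nu-\nu'|\le\|g_\nu g_{\nu'}^{-1}\|=\|(g_\nu g)(g_{\nu'}g)^{-1}\|\lesssim\tau^{dC_0}.$$
So there are only $O(\tau^C)$ such sectors, and (2.10) is
$$\lesssim B^Ch^{-n/2}\big(\tau^{-\kappa}+\tau^Ch^{n/2}\big).$$
Choose $\beta'$ so small that the second term in parentheses is at most the first. Then choose $\beta$ so small that $B^{C+2}\le\tau^\kappa$. Summing over the dyadic ranges gives (ii). ∎

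## 3. Proofs of Theorems 1.1–1.2

*Proof of Theorem 1.1.* By John's theorem, $K$ is a translate of $R_1g^TK_0$, where $g\in SL_d(\mathbb R)$, $\mathbb B_1\subset K_0\subset\mathbb B_d$ and $R_1^d\asymp|K|$. Put
$$\Lambda:=g\theta^{-1}\mathbb Z^d,\qquad p(r,\theta):=\sup_x|P(r\theta g^TK_0+x)|.$$
Then $p(r,\theta)$ is the largest discrepancy of $\Lambda^*$ in a translate of $rK_0$, and $D(\theta K)=\sup_{r\le R_1}p(r,\theta)$. For bounded $r$ we have $p(r,\theta)\lesssim N(\Lambda)$ by (2.1) and (2.2). This has mean $O(1)$ by Lemma 2.1(i).

Now let $R$ be large and $R\le r\le\frac32R$. Put
$$h_0:=R^{-2d/(d+1)},\qquad\gamma:=\frac\beta{2d},$$
and choose a dyadic number $\varepsilon\asymp h_0^{1+\gamma}$. The function $F:=\sum_{h\ge\varepsilon}F_h$ is smooth and satisfies $0\le F\le\mathbf 1_{K_0}$. It equals $1$ where $\delta\ge2\varepsilon$, and in particular on $(1-2\varepsilon)K_0$. Therefore
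$$F(\cdot/r)\le\mathbf 1_{rK_0}\le F(\cdot/r'),\qquad r':=\frac r{1-2\varepsilon}\le2R.$$
The integrals of these three functions differ by $O(\varepsilon R^d)$. Poisson summation over $\Lambda^*$ gives
$$\sup_{R\le r\le3R/2}p(r,\theta)\lesssim\varepsilon R^d+\sum_{h\ge\varepsilon}\mathcal M_R[\hat F_h](\Lambda).$$

For $h>h_0^{1-\gamma}$ we use Proposition 2.4(i). For $h\le h_0^{1-\gamma}$ we have
$$R^dh^{(d+1)/2}\le h_0^{-\gamma(d+1)/2}\le h^{-\beta},$$
so Proposition 2.4(ii) applies. Since $R^dh_0=h_0^{-n/2}=R^{a_d}$, summing the two geometric series yields
$$\int\sup_{R\le r\le3R/2}p(r,\theta)\,d\theta\lesssim h_0^{-\frac n2+\gamma}+h_0^{-\frac n2(1-\gamma)}+h_0^{(1+\gamma)(\beta-\frac n2)}\lesssim h_0^{-\frac n2+\gamma}.$$
The right side equals $R^{a_d-d\sigma}$ with $\sigma:=2\gamma/(d+1)$. Summing over $R=(2/3)^jR_1$, $j\ge1$, down to bounded $R$ proves (1.3). ∎

*Proof of Theorem 1.2.* We may assume that $0\in\operatorname{int}K$. Constants may now depend on $K$. For $T=2^k$ let
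$$\mathcal E_T:=\{\theta:D(T\theta K)>T^{a_d-\sigma}\},$$
and set $\mathcal E:=\limsup_{k\to\infty}\mathcal E_{2^k}$. Then (i) holds by the definition of $D$.

If $\|\theta-\theta'\|\le T^{-2}$, then
$$(1-CT^{-2})\theta'K\subset\theta K\subset(1+CT^{-2})\theta'K.$$
For large $T$ this gives $D(T\theta K)\le D(2T\theta'K)+CT^{d-2}$. Since $a_d-\sigma>d-2$, we get $D(2T\theta'K)>\frac12T^{a_d-\sigma}$ on the $T^{-2}$-neighborhood of $\mathcal E_T$. By Theorem 1.1 and Markov's inequality, this neighborhood has measure $O(T^{-(d-1)\sigma})=O(T^{-2\sigma})$.

Let $m=\dim SO(d)$. It follows that $\mathcal E_T$ is covered by $O(T^{2(m-\sigma)})$ balls of radius $T^{-2}$. Summing over dyadic $T$ shows that the $s$-dimensional Hausdorff measure of $\mathcal E$ vanishes for every $s>m-\sigma$. This proves (ii). ∎

## Appendix A. Exponential sums over random lattices

**Definition A.1.** For $B\ge1$, a *$B$-phase* is a function $H(\zeta)=\zeta_dG(\zeta'/\zeta_d)$ on $\{\zeta_d>0\}$, where $G\in C^\infty(\mathbb R^n)$ satisfies
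$$G(0)=0,\qquad\nabla G(0)=0,\qquad B^{-1}\le G''\le B.$$

On fixed compact subsets of the half-space, $\|H\|_{C^2}\lesssim B$. No bound on higher derivatives is assumed.

This class is invariant under parabolic rescaling. For $0<\alpha\le1$ and $\nu\in\mathbb Z^n$ put
$$T_\nu y:=(\alpha y'+\alpha y_d\nu,\ y_d),\qquad g_\nu:=\alpha^{n/d}T_\nu^{-1}\in SL_d(\mathbb R).\tag{A.1}$$
Then
$$H(T_\nu y)=\alpha^2H_\nu(y)+(\text{a linear function of }y),\tag{A.2}$$
where $H_\nu$ is the $B$-phase associated with $\alpha^{-2}\big(G(\alpha\nu+\alpha\eta)-G(\alpha\nu)-\alpha\nabla G(\alpha\nu)\cdot\eta\big)$. This identity does not require the normalization of $G$ at $0$.

Fix $\omega\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. To *split into sectors* means to multiply by the functions $\omega(\zeta'/(\alpha\zeta_d)-\nu)$. At $\zeta=T_\nu y$ this cutoff equals $\omega(y'/y_d)$.

Let $\tau\ge1$. Let $a$ be a smooth function, supported in $\{\frac12\le\zeta_d\le2,\ |\zeta'|_\infty\le\zeta_d\}$, with
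$$|a|+|\zeta\cdot\nabla a|+\tau^{-1/2}|\nabla a|\le1.\tag{A.3}$$
For $Z\ge1$ define
$$\mathcal S(\Lambda):=Z^{-d}\sup_{1\le s\le2}\ \sup_{x\in\mathbb R^d}\Big|\sum_{z\in\Lambda}a(sz/Z)\,e\big(\tau H(sz/Z)+x\cdot z\big)\Big|.\tag{A.4}$$
By (2.2), $\mathcal S\lesssim N$.

**Proposition A.2.** *There is $\kappa\in(0,1)$, depending only on $d$, with the following property. If $H$ is a $B$-phase and $Z^d\ge\max(1,\tau^{n/2}/B)$, then*
$$\int_X\mathcal S\,d\mu\lesssim B^C\tau^{-\kappa}.$$

We need two lemmas. The first compares sums with integrals.

**Lemma A.3.** *If $F$ is Lipschitz and supported in a fixed ball, and $U\ge1$, then*
$$\sup_x\Big|\sum_{z\in\Lambda}F(z/U)\,e(x\cdot z)\Big|\lesssim N(\Lambda)\,U^d\Big(\|\hat F\|_\infty+\frac{\operatorname{Lip}F}U\Big).$$

*Proof.* By (2.2), for every $y$,
$$\sum_{z\in\Lambda}\big|F(z/U)-F((z-y)/U)\big|\lesssim N(\Lambda)\,U^{d-1}|y|\operatorname{Lip}F.$$
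We may therefore replace $F(\cdot/U)$ by its convolution with $e^{-\pi|\cdot|^2}$. By Poisson summation the sum becomes $U^d\sum_{k\in\Lambda^*}\hat F(U(k-x))\,e^{-\pi|k-x|^2}$. Now use (2.1). ∎

The second lemma expresses that a random linear vector field is far from tangent to the surface parametrized by $\nabla H$, even after a dilation and a translation have been added to it.

Write $\bar\eta:=(\eta,1)$ and $p(\eta):=\nabla H(\bar\eta)$, so that $p(\eta)\cdot\bar\eta=G(\eta)$. For a fixed cube $Q\subset\mathbb R^n$ and a $d\times d$ matrix $W$, set
$$\Theta(W):=\sup_{t\in\mathbb R,\ y\in\mathbb R^d}\int_Q\frac{d\eta}{1+|p(\eta)\cdot W\bar\eta+tG(\eta)+y\cdot\bar\eta|}.$$
Let $\mathfrak B$ be the unit ball in the space of trace-free matrices, with normalized Lebesgue measure $dY$.

**Lemma A.4.** *There is $c_0\in(0,1)$ such that, for $A\ge1$,*
$$\int_{\mathfrak B}\int_{\mathfrak B}\Theta\big(A(Y-Y')\big)\,dY\,dY'\lesssim BA^{-c_0}.$$

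*Proof.* Let $m=d+2$ and $\epsilon=A^{-1/6}$. Call $(\eta_1,\dots,\eta_m)\in Q^m$ *spread* if any $d$ of the vectors $\bar\eta_j$ have determinant at least $\epsilon$ in modulus. These determinants are fixed nonzero polynomials, so the tuples that are not spread have measure $O(\epsilon^c)$.

Fix a spread tuple and put $p_j:=p(\eta_j)$. For $j\ne k$ we have $|\eta_j-\eta_k|\gtrsim\epsilon$, and hence
$$(p_j-p_k)\cdot\bar\eta_j=G(\eta_j)-G(\eta_k)-\nabla G(\eta_k)\cdot(\eta_j-\eta_k)\gtrsim\epsilon^2/B.$$
In a triangle formed by three of the points $p_j$, each vertex therefore has distance $\gtrsim\epsilon^2/B$ from the opposite segment. The shortest altitude of a triangle has its foot on the opposite segment. Thus all three altitudes are $\gtrsim\epsilon^2/B$.

Consider the linear map
$$\mathcal T(W,y):=(p_j\cdot W\bar\eta_j+y\cdot\bar\eta_j)_{j=1}^m.$$
Given $j$, divide the other $d+1$ indices into a group of $d-1$ and a group of two. Let $k(\cdot)$ be the determinant with the $d-1$ vectors $\bar\eta_i$ of the first group. Let $\ell$ be an affine function with unit gradient that vanishes at the two points $p_i$ of the second group and satisfies $|\ell(p_j)|\gtrsim\epsilon^2/B$.

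The vector $(\ell(p_i)k(\bar\eta_i))_i$ equals $\mathcal T(W,y)$ for some $y$ and some $W$ with $\|W\|\lesssim1$. Only its $j$th entry is nonzero, and that entry has modulus $\gtrsim\epsilon^3/B$. So every coordinate vector of $\mathbb R^m$ has the form $\mathcal T(W,y)$ with $\|W\|\lesssim B\epsilon^{-3}$.

The vectors $\mathcal T(tI,y)$ span a space of dimension at most $d+1<m$. Let $v$ be a unit vector orthogonal to this space. Then $L(W):=v\cdot\mathcal T(W,y)$ is independent of $y$. It has norm $\gtrsim\epsilon^3/B$ by the previous paragraph. Since $L(I)=0$, its restriction to trace-free matrices has the same norm. For all $t$ and $y$, some entry of $\mathcal T(W+tI,y)$ has modulus $\gtrsim|L(W)|$.

Writing the $m$th power of the integral as an integral over $Q^m$, we obtain
$$\Theta(W)^m\lesssim\epsilon^c+\int_{\text{spread}}\frac{d\eta_1\cdots d\eta_m}{1+|L(W)|}.$$
Finally,
$$\int_{\mathfrak B}\frac{dY}{1+A|L(Y-Y')|}\lesssim(A\|L\|)^{-1/2}\lesssim B^{1/2}A^{-1/4},$$
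and Hölder's inequality gives the claim. ∎

*Proof of Proposition A.2.* Put $A:=\tau^{1/20}$ and $J:=\lceil A^{c_0/4}\rceil$. Since $\mathcal S\lesssim N$, we may assume that $\tau$ is large and that $B\le J^{1/3}$.

*Step 1: perturbing the lattice.* For $Y\in\mathfrak B$ let $b_Y:=\exp(AY/\tau)$. By invariance of $\mu$,
$$\int_X\mathcal S\,d\mu=\int_X\int_{\mathfrak B}\mathcal S(b_Y\Lambda)\,dY\,d\mu(\Lambda).$$
Fix $\Lambda$ and write the points of $b_Y\Lambda$ as $b_Yz$ with $z\in\Lambda$. Choose measurable $s(Y)$ and $x(Y)$ that realize at least half of the supremum in $\mathcal S(b_Y\Lambda)$, the linear phase being written as $x(Y)\cdot z$.

Divide $[1,2]$ into $J$ equal intervals with left endpoints $s_j$. Let $\mathfrak B_j$ be the set of $Y$ for which $s=s(Y)$ lies in the $j$th interval. For such $Y$ and $\zeta=z/Z$, (A.3) and Taylor's formula give
$$a(sb_Y\zeta)\,e\big(\tau H(sb_Y\zeta)\big)=a(s_j\zeta)\,e\big(\tau sH(\zeta)+As\nabla H(\zeta)\cdot Y\zeta\big)+O\Big(\frac1J+\frac A{\sqrt\tau}+\frac{BA^2}\tau\Big).$$
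The error is $O(B/J)$, and it vanishes outside a fixed ball.

Fix a nonnegative $w\in C_c^\infty(\{\zeta_d>0\})$ that equals $1$ on $\{\frac14\le\zeta_d\le2,\ |\zeta'|_\infty\le\zeta_d\}$. Then $|a(s_j\zeta)|\le w(\zeta)$. Still writing $\zeta=z/Z$, define
$$\mathcal K(t,W):=Z^{-d}\sup_x\Big|\sum_{z\in\Lambda}w(\zeta)\,e\big(tH(\zeta)+\nabla H(\zeta)\cdot W\zeta+x\cdot z\big)\Big|.$$
On each $\mathfrak B_j$, remove the absolute value by a unimodular factor depending on $Y$. Then interchange the sum and the integral, and apply the Cauchy–Schwarz inequality in $z$. This gives
$$\int_{\mathfrak B}\mathcal S(b_Y\Lambda)\,dY\lesssim\frac{BN}J+N^{1/2}\sum_{j=1}^J\Big(\int_{\mathfrak B_j}\int_{\mathfrak B_j}\mathcal K(t,W)\,dY\,dY'\Big)^{1/2}.\tag{A.5}$$
Here $N=N(\Lambda)$ and, with $s'=s(Y')$,
$$t=\tau(s-s'),\qquad W=A(sY-s'Y').$$
In particular $|t|\le\tau/J$ and $\|W\|\le4A$.

*Step 2: the case $|t|\ge A^4$.* Let $T\le|t|<2T$, where $T=2^kA^4$ and $k\ge0$. Put $M:=J^{1/6}$ and $\alpha:=(M/T)^{1/2}$, so that $A\alpha\le1$. Split $w$ into $O(\alpha^{-n})$ sectors and substitute $\zeta=T_\nu y$. By (A.2), the sum over the sector $\nu$ becomes a sum as in Lemma A.3, over the lattice $g_\nu\Lambda$, with
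$$U^d=Z^d\alpha^n\ge J^{n/2}/B,\qquad F(y)=w_\nu(y)\,e\big(t\alpha^2H_\nu(y)\big).$$
The amplitude is
$$w_\nu(y)=w(\zeta)\,\omega(y'/y_d)\,e\big((\nabla H(\zeta)-p(\alpha\nu))\cdot W\zeta\big),$$
and all linear terms have been absorbed in $x$. Since $\nabla H(\zeta)=p(\alpha\nu+\alpha y'/y_d)$, we have $\|w_\nu\|_{C^1}\lesssim1+BA\alpha\lesssim B$. Hence $\operatorname{Lip}F\lesssim BM$.

The second $y_1$-derivative of $t\alpha^2H_\nu$ has modulus $\gtrsim M/B$. Van der Corput's lemma [St, Chapter VIII, §1.2] states that $|\int e(\phi)\psi|\lesssim(\inf|\phi''|)^{-1/2}\|\psi'\|_1$ for $\psi$ compactly supported in an interval. It gives $\|\hat F\|_\infty\lesssim B^{3/2}M^{-1/2}$.

Moreover $U\ge J^{1/3}/B\ge1$, because $n/(2d)\ge1/3$. Lemma A.3 now yields
$$\mathcal K(t,W)\lesssim B^2J^{-1/12}\,\alpha^n\sum_\nu N(g_\nu\Lambda).$$
The average on the right depends only on $T$ and $\Lambda$, and its $\mu$-integral is $O(1)$. Summing over the $O(\log\tau)$ values of $T$, we obtain a function $N_1$ on $X$ such that
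$$\mathcal K(t,W)\lesssim B^2J^{-1/12}N_1(\Lambda),\qquad\int N_1\,d\mu\lesssim\log\tau.\tag{A.6}$$

*Step 3: the case $|t|<A^4$.* Apply Lemma A.3 with $U=Z$ and
$$F(\zeta)=w(\zeta)\,e\big(tH(\zeta)+\nabla H(\zeta)\cdot W\zeta\big).$$
Since $Z\ge\tau^{1/3}/B$, we have $\operatorname{Lip}F/Z\lesssim B^2A^4\tau^{-1/3}\lesssim B^2/J$.

The phase in the integral $\hat F(-y)$ is homogeneous of degree one. In the coordinates $\zeta=\rho\bar\eta$ it equals
$$\rho\,\big(tG(\eta)+p(\eta)\cdot W\bar\eta+y\cdot\bar\eta\big).$$
One integration by parts in $\rho$ gives $\|\hat F\|_\infty\lesssim\Theta(W)$, for a suitable fixed cube $Q$. Write $W=sA(Y-Y')+(At/\tau)Y'$. The last term changes $p(\eta)\cdot W\bar\eta$ by $O(BA^5/\tau)=O(1)$. As $s\ge1$, it follows that $\Theta(W)\lesssim\Theta(A(Y-Y'))$. Thus
$$\mathcal K(t,W)\lesssim N(\Lambda)\Big(\Theta\big(A(Y-Y')\big)+\frac{B^2}J\Big).\tag{A.7}$$

*Step 4: conclusion.* Insert (A.6) and (A.7) into (A.5). For the terms independent of $Y,Y'$, use $\sum_j|\mathfrak B_j|=1$. For the term containing $\Theta$, extend the integration to $\mathfrak B\times\mathfrak B$ and use Lemma A.4. The result is
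$$\int_{\mathfrak B}\mathcal S(b_Y\Lambda)\,dY\lesssim B\Big(J^{-1/2}N+J^{-1/24}(NN_1)^{1/2}+JA^{-c_0/2}N\Big).$$
We have $JA^{-c_0/2}\lesssim J^{-1}$. Integration over $X$ therefore gives
$$\int_X\mathcal S\,d\mu\lesssim BJ^{-1/24}(\log\tau)^{1/2}.$$
Since $J\asymp\tau^{c_0/80}$, this proves the proposition. ∎

**Corollary A.5.** *Under the assumptions of Proposition A.2, $\mathbb E_g\mathcal S\lesssim1$ for all $g\in SL_d(\mathbb R)$. Moreover, there is $C_0$, depending only on $d$, such that*
$$\mathbb E_g\mathcal S\lesssim B^C\tau^{-\kappa}\qquad\text{whenever }\|g\|\ge\tau^{C_0}.$$

*Proof.* The first claim follows from $\mathcal S\lesssim N$ and Lemma 2.1(i).

The function $a\,e(\tau H)$ has Lipschitz constant $O(B\tau)$. A linear change of the lattice in the factor $e(x\cdot z)$ is absorbed by the supremum over $x$. So (2.2) gives
$$|\mathcal S(b\Lambda)-\mathcal S(\Lambda)|\lesssim B\tau N(\Lambda)\|b-I\|,\qquad\|b-I\|\le\tfrac12.$$
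By (2.3), the function $f:=\mathcal S\,\varrho(N/\tau)$ satisfies the hypothesis of Lemma 2.1(ii) with $M\lesssim B\tau^2$. Also $f\le\mathcal S\le f+CN^2/\tau$. Hence
$$\mathbb E_g\mathcal S\lesssim\int_X\mathcal S\,d\mu+B\tau^2\|g\|^{-c}+\tau^{-1},$$
and it suffices to take $C_0=3/c$. ∎
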